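\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\begin{document}
\title{On the Hausdorff dimension of boundaries of quadratic Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The post-critical set of a quadratic polynomial with a fixed Siegel disk has area zero, but it can have Hausdorff dimension two. We show that the boundary of the disk is much smaller. Its Hausdorff dimension is at most a constant $d_*<2$ independent of the rotation number, and it equals one whenever the boundary misses the critical point. Its upper box dimension can nevertheless be two.
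\end{abstract}
\maketitle

\section{Introduction}
Consider the family
$$P_\alpha(z)=e^{2\pi i\alpha}z+z^2,\qquad \alpha=[0;a_1,a_2,\dots]\ \text{irrational},$$
and write $p_n/q_n$ for the approximants of $\alpha$. By \cite{Br,Yo}, $P_\alpha$ has a Siegel disk $\Delta_\alpha$ around $0$ exactly when $\alpha$ is a Brjuno number. The boundary $\partial\Delta_\alpha$ lies in the closure $\mathcal P_\alpha$ of the orbit of the critical point $c$.

For $\alpha$ of bounded type, $\partial\Delta_\alpha$ is a quasicircle through $c$ \cite{Do}, and $1<\dim_H\partial\Delta_\alpha<2$, with an upper bound depending on $\sup a_n$ \cite{GJ,Mc}. For some other $\alpha$ it is a smooth curve \cite{ABC}. Its area was shown to vanish for almost every $\alpha$ in \cite{PZ}, and for $\alpha$ of high type (all $a_n$ large) in \cite{Ch}. The closest results to ours are due to Lim \cite{Lim} and to Cheraghi, DeZotti and Yang \cite{CDY}, respectively:

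\begin{theorem}\label{T0}
The set $\mathcal P_\alpha$ has area zero for every $\alpha$. If $\alpha$ is of sufficiently high type and is not a Herman number, then $\dim_H\mathcal P_\alpha=2$.
\end{theorem}

So $\partial\Delta_\alpha$ inherits no dimension bound from $\mathcal P_\alpha$. To our knowledge it has remained open whether $\dim_H\partial\Delta_\alpha$ can equal $2$, or come arbitrarily close to $2$. We answer both questions, with no restriction on the rotation number.

\begin{theorem}\label{T1}
There is a constant $d_*<2$ such that $\dim_H\partial\Delta_\alpha\le d_*$ for every Brjuno number $\alpha$.
\end{theorem}

\begin{theorem}\label{T2}
If $\alpha$ is a Brjuno number and $c\notin\partial\Delta_\alpha$, then $\dim_H\partial\Delta_\alpha=1$.
\end{theorem}

For example, take $a_1$ large and $a_{n+1}=2^{a_n}$. This $\alpha$ is a Brjuno number of high type and is not a Herman number, so $c\notin\partial\Delta_\alpha$ by \cite{SY}. Hence $\dim_H\partial\Delta_\alpha=1$, while $\dim_H\mathcal P_\alpha=2$. The choice of dimension matters:

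\begin{theorem}\label{T3}
For a dense set of Brjuno numbers $\alpha$, the upper box dimension of $\partial\Delta_\alpha$ is $2$.
\end{theorem}

We need estimates that do not deteriorate when a partial quotient is huge, as Qiao and Qu \cite{QQ} did when they removed the growth condition from the work of Buff and Ch\'eritat \cite{BC} on perturbed Siegel disks. In both settings a near-parabolic return map is compared with a polynomial vector field, but the error is not summed along the long passage near the fixed point. One works instead in a perturbed Fatou coordinate, here an approximate one, covering the whole passage. To do this at every level of a fixed map, we use a priori bounds from the preprints of Dudko--Lyubich \cite{DL} and Dudko--Lim \cite{DLi}, quoted as Theorem \ref{TB}.

\section{Applying nested coordinates to boundaries of Siegel disks}
This section reduces Theorems \ref{T1} and \ref{T2} to Proposition \ref{P}. Put $f=P_\alpha$, $\Delta=\Delta_\alpha$ and
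$$l_n=|q_n\alpha-p_n|,\qquad A_n=l_n/l_{n+1}>1.$$
The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ never depend on $\alpha$ or $n$, and $\eta$ denotes various small positive constants of this kind. Recall that $l_{n+2}<l_n/2$ and $l_n\asymp1/q_{n+1}$.

Let $\HH$ be the upper half-plane. Given decreasing simply connected domains $U_n\ni0$, with Riemann maps $\varphi_n:(\mathbb D,0)\to(U_n,0)$, set
$$R_n(Z)=\varphi_n(e^{2\pi il_nZ}),\qquad Z\in\HH.$$
The \emph{height} and the \emph{scale} of $z=R_n(Z)$ are $y_n(z)=\im Z$ and $r_n(z)=|R_n'(Z)|$. Thus $2\pi l_ny_n$ is the Green function of $U_n$ with pole $0$. The inclusion $U_{n+1}\subset U_n$ lifts to a univalent map $\chi_n:\HH\to\HH$ with $R_n\circ\chi_n=R_{n+1}$.

\begin{proposition}\label{P}
There are universal constants $n_0$, $C>1$ and $0<\delta<1$ such that, for every Brjuno number $\alpha$, there are such domains $U_n\supset\overline\Delta\cup\{c\}$, $n\ge n_0$, with the following properties.
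\begin{itemize}
\item[(a)] $y_n\ge\delta$ on $U_{n+1}$, $y_n(c)\le C$, and $|f^j|\le C$ on $U_n$ for $0\le j\le q_{n+1}$.
\item[(b)] If $y_n(z)\le Y$, then $|f^j(z)-c|\le C(Y)\,r_n(c)$ for some $0\le j\le q_{n+1}$.
\item[(c)] There are $\kappa_n\ge0$ and a positive Lipschitz function $\Lambda_n$ on $[0,\infty)$, with $\Lambda_n(0)\asymp1$, with $1\le(\log\Lambda_n)'\le C$ a.e.\ on $[0,\kappa_n]$, and equal to a constant $\asymp A_n$ on $[\kappa_n,\infty)$, such that for $\im Z\ge\delta/2$,
$$|\chi_n'(Z)|\asymp\frac1{\Lambda_n(\im\chi_n(Z))}\lesssim\frac1{\min(\im Z,A_n)}.$$
\item[(d)] The difference $\im\chi_n(Z)-\im Z/A_n-\kappa_n$ is at most $C$ for $\im Z\ge\delta/2$, and at least $-C$ for $\im Z\ge A_n$.
\end{itemize}
\end{proposition}

For high type, estimates like (c) appear in \cite{Ch,CDY}, and (d) is a counterpart of the key distortion lemma of \cite{Lim}. We prove the proposition in Section 3 and assume it for the rest of this section.

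Cut the half-cylinder $\{\im Z\ge\delta/2\}/l_n^{-1}\ZZ$ into rows of height $1$, and each row into rectangles of width between $1/2$ and $1$. Their images under $R_n$ are the \emph{rows} and \emph{boxes} of level $n$. By Koebe's theorem, $r_n$ is comparable on a box $Q$ to its value $|Q|$ at the center, so $\diam Q\lesssim|Q|$ and $\area Q\asymp|Q|^2$. For $1<s\le2$ and $E\subset\{\delta/2\le y_n<\infty\}$, define
$$N_n^s(E)=\sup_{\text{rows of level }n}\ \sum_{Q\text{ in the row},\ Q\cap E\neq\emptyset}|Q|^s.$$
The \emph{cost} of a cover is the sum of the $s$-th powers of its diameters.

\begin{lemma}\label{L1}
Let $Q$ be a box of level $n$, and let $\Lambda$ be a value of $\Lambda_n\circ y_n$ on $Q$.
\begin{itemize}
\item[(1)] Each row of level $n+1$ has $O(\Lambda)$ boxes $Q'$ meeting $Q$, and these satisfy $|Q'|\asymp|Q|/\Lambda$.
\item[(2)] For $h\ge1$, the set $Q\cap\{\delta\le y_{n+1}\le h\}$ has a cover of cost $\lesssim|Q|^s(h/\Lambda)^{s-1}$.
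\end{itemize}
\end{lemma}
\begin{proof}
Lift $Q$ to a rectangle $\tilde Q$, and work in $\{\im Z\ge\delta/2\}$. By (c), within distance $3\eta\Lambda$ of $\chi_n^{-1}(\tilde Q)$ we have $|\chi_n'|\asymp1/\Lambda$, and $\chi_n$ stays within distance $1$ of $\tilde Q$.

Cut a horizontal strip of thickness $h\le\eta\Lambda$ into squares. On each square meeting $\chi_n^{-1}(\tilde Q)$, place a column of width $h$ and height $\eta\Lambda$. The images of these columns are disjoint, have area $\asymp h/\Lambda$, and lie within distance $1$ of $\tilde Q$. So there are $O(\Lambda/h)$ such squares. This gives (1) if $\eta\Lambda\ge1$, and (2) if $h\le\eta\Lambda$. If $\Lambda$ is bounded, compare the areas of the boxes themselves. If $h>\eta\Lambda$, use the cover $\{Q\}$.
\end{proof}

\begin{lemma}\label{L2}
There are $C_s$, $Y_s>1$ and $\lambda_s<1$, depending only on $s$, such that:
\begin{itemize}
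\item[(1)] $N^s_{n+1}(E)\le C_sN^s_n(E)$;
\item[(2)] if $y_k\ge Y_s$ on $E$ for $n\le k\le m$, then $N^s_m(E)\le C_s\lambda_s^{m-n}N^s_n(E)$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose $y_n\ge Y\ge0$ on $E$, and fix a row of level $n+1$. By Lemma \ref{L1}, a row of level $n$ at height $y$ contributes $\lesssim\Lambda_n(y)^{1-s}N_n^s(E)$ to its sum. We have $\Lambda_n(y)\gtrsim e^y$ for $y\le\kappa_n$, and by (d) only boundedly many rows above $\kappa_n$ contribute. Hence
\begin{equation}\label{E1}
N^s_{n+1}(E)\le C_s'\big(e^{-(s-1)Y}+A_n^{1-s}\big)N_n^s(E).
\end{equation}
This proves (1).

Next, fix a large $A$, and let $k<k'$ satisfy $L:=l_k/l_{k'}\le A^2$. Suppose that $y_k,\dots,y_{k'}\ge Y$ on $E$, with $Y$ large in terms of $A$. By (d), $\chi_i'(Z)=1/A_i+O(1/\im Z)$ for $\im Z\ge2A_i$. So $\chi_k\circ\dots\circ\chi_{k'-1}$ has derivative of modulus between $1/(2L)$ and $2/L$ within distance $3L$ of $R_{k'}^{-1}(E)$. Moreover, $y_k-y_{k'}/L$ is within $4C$ of a constant on $E$, since $\sum_{i\ge k}l_i\le4l_k$. Counting columns as in Lemma \ref{L1} gives
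\begin{equation}\label{E2}
N_{k'}^s(E)\lesssim L^{1-s}N_k^s(E),
\end{equation}
with a constant independent of $A$.

Now split the steps from $n$ to $m$ into single steps with $A_k\ge A$, blocks with $A\le L\le A^2$, and short blocks with $L<A$. We can arrange that a short block occurs only at the end or just before one of the single steps. Take $A$, and then $Y_s$, large. By \eqref{E1} and \eqref{E2}, each piece that is not short, together with any short block preceding it, gains a factor $1/2$. Each piece has $O(\log A)$ steps, and (2) follows.
\end{proof}

The next lemma is where $\partial\Delta$ differs from $\mathcal P_\alpha$.

\begin{lemma}\label{L3}
If $\sum_nN_n^s(\partial\Delta)<\infty$, then $\dim_H\partial\Delta\le s$.
\end{lemma}
\begin{proof}
Write $X=\partial\Delta$ and fix $n$. Choose $z_0\in\Delta\setminus\{0\}$ with $y_n(z_0)\le\min_Xy_n+1$. For $k\ge n$, put
$$b_k=2C\sum_{i\ge k}l_i/l_k,\qquad X_k=\{z\in X:\ y_k(z)>y_k(z_0)+b_k\}.$$
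Then $2C\le b_k\le8C$ and $b_k=b_{k+1}/A_k+2C$.

We first show that $X_k=\emptyset$ for large $k$. By (a), every limit of the maps $\varphi_k$ sends $\mathbb D$ onto a domain of points with bounded orbits. This domain contains $0$, so it lies in $\Delta$. Therefore $\max_Xl_ky_k\to0$. On the other hand, $2\pi l_ky_k(z_0)$ is at least the value at $z_0$ of the Green function of $\Delta$. This proves the claim.

The set $X\setminus X_n$ meets boundedly many rows of level $n$, so it has a cover of cost $\lesssim N_n^s(X)$. It remains to cover the sets $X_k\setminus X_{k+1}$. Put $h=y_{k+1}(z_0)+b_{k+1}$.

If $y_{k+1}(z_0)\ge A_k$, then (d) gives, for $z\in X\setminus X_{k+1}$,
$$y_k(z)\le\kappa_k+h/A_k+C\le y_k(z_0)+b_k.$$
So $X_k\setminus X_{k+1}$ is empty.

If $y_{k+1}(z_0)<A_k$, then $\Lambda_k(y_k(z_0))\gtrsim h$ by (c), and $y_k\le\kappa_k+O(1)$ on $X\setminus X_{k+1}$ by (d). At a point of $X_k\setminus X_{k+1}$ of height $y_k(z_0)+t$, we therefore have $\Lambda_k\gtrsim e^th$. By Lemma \ref{L1}(2), this set has a cover of cost $\lesssim\sum_{t\ge0}e^{-(s-1)t}N_k^s(X)$.

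Altogether $X$ has a cover of cost $\lesssim(s-1)^{-1}\sum_{k\ge n}N_k^s(X)$, which tends to $0$ as $n\to\infty$.
\end{proof}

Let $M_n(s)$ be the sum of $|Q|^s$ over the lowest row of level $n$. The integral means of $|R_n'|^s$ decrease with the height, so $N_n^s(E)\lesssim M_n(s)$ for every $E$. By (a), the annuli
$$T_n=\{\delta/2\le y_n<\delta\}$$
are disjoint and uniformly bounded. Also $\area T_n\asymp M_n(2)$.

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $n$. For $k\ge n$, let $E_k$ be the set where $\delta/2\le y_k\le Y_2$ and $y_i>Y_2$ for $n\le i<k$. These sets cover every $T_m$ with $m\ge n$. By Lemma \ref{L2},
$$\area E_k\lesssim N_k^2(E_k)\lesssim\lambda_2^{k-n}M_n(2).$$
Hence $\sum_{m\ge n}M_m(2)\lesssim M_n(2)$. So the tails of this series decrease geometrically, and $M_n(2)\le C_\alpha\lambda^n$ with a universal $\lambda<1$. Lemma \ref{L2}(1) gives $M_n(3/2)\le C_\alpha L^n$ with a universal $L$. Choose a universal $t\in(0,1)$ with $\lambda^{1-t}L^t<1$. By H\"older's inequality,
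$$M_n(2-t/2)\le M_n(2)^{1-t}M_n(3/2)^t\le C_\alpha(\lambda^{1-t}L^t)^n.$$
Lemma \ref{L3} gives the theorem with $d_*=2-t/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By (a), $r_n(c)^2\lesssim\area T_n\to0$. If $\min_{\partial\Delta}y_n$ were bounded along a subsequence, then (b) and the invariance of $\partial\Delta$ would give $c\in\partial\Delta$. So this minimum tends to $\infty$. Lemmas \ref{L2}(2) and \ref{L3} now give $\dim_H\partial\Delta\le s$ for every $s>1$. Since $\partial\Delta$ is a nondegenerate continuum, its dimension is $1$.
\end{proof}

\section{The proof of Proposition \ref{P}}
The proof has four parts. The first two construct $U_n$, an open substitute for the pseudo-Siegel disks of \cite{DL}. The last two carry out the comparison with a vector field. Until the final paragraph, $\alpha$ is of bounded type. We always take $n\ge n_0$, and we enlarge the universal number $n_0$ when needed.

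\subsection{External coordinate}
The set $\overline\Delta$ is a quasidisk, and $f|_{\partial\Delta}$ is conjugate to a rotation. Let $(c_k)_{k\in\ZZ}$ be the orbit of $c_0=c$ in $\partial\Delta$. Write $\|I\|$ for the invariant probability measure of an arc $I$, and say that $I$ has \emph{level $n$} if $\|I\|=l_n$. Put $\Omega=\mathbb C\setminus\overline\Delta$ and $B_0=2c-\overline\Delta$. Let $B_k$ be the component of $f^{-k}(B_0)$ containing $c_{-k}$.

\begin{theorem}\label{TB}
There is a constant $K$ such that the following hold for all $\alpha$ of bounded type.
\begin{itemize}
\item[(1)] {\rm(\cite[Theorem 1.1]{DL})} If $I_-,I,I_+$ are consecutive arcs of level $n$, then the curves in $\Omega$ joining $I$ to $\partial\Delta\setminus(I_-\cup I\cup I_+)$ have extremal width at most $K$.
\item[(2)] {\rm(\cite[Theorem A]{DLi})} Each $B_k$ lies in a closed $K$-quasidisk $\hat B_k$ such that $\hat B_k\setminus\{c_{-k}\}$ is within hyperbolic distance $K$, in $\Omega$, of the geodesic from $\infty$ to $c_{-k}$. If $q_n\le k<q_{n+1}$, then $\diam B_k\le K|c_{-k}-c_{q_n-k}|$.
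\end{itemize}
\end{theorem}

As in \cite{PM,DLi}, we uniformize the exterior. Let $\pi:\HH\to\Omega$ be the universal covering of period $1$, extended to $\RR$, with $\pi(0)=c$. We call $y$ the \emph{depth} of $\pi(x+iy)$. Let $g:\RR\to\RR$ lift $f|_{\partial\Delta}$. By Theorem \ref{TB}(2),
\begin{equation}\label{E3}
\pi^{-1}(\hat B_0)\subset\{x+iy:\ \dist(x,\ZZ)\lesssim y\}.
\end{equation}
The double covering $f:\Omega\setminus B_0\to\Omega$ lifts to a conformal map onto $\HH$. By reflection and composition we obtain:
\begin{itemize}
\item[$(*)$] If an open interval $J$ contains no lift of $c_1,\dots,c_j$, then $g^{-j}|_J$ extends univalently to $\mathbb C\setminus(\RR\setminus J)$. The extension sends $\HH$ into $\HH$ and lifts a branch of $f^{-j}$.
\end{itemize}

Seen from $\infty$ in $\Omega\setminus B_0$, an arc $\pi(I)$ has harmonic measure $|g(I)|/2$, and $B_0$ has harmonic measure $1/2$. Hence $|g(I)|\le2|I|$, and by \eqref{E3} some point $p\in B_0$ has depth $\gtrsim1$.

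If $\|I\|=3l_n$, then $I$ and $g^{-1}(I)$ are disjoint modulo $1$, so $|I|\le2/3$. Theorem \ref{TB}(1) therefore implies that adjacent intervals of level $n$ have comparable lengths.

Define $\mu_n(x)$ by $\|[x-\mu_n(x),x+\mu_n(x)]\|=2l_n$, and put $m_n=(\mu_n+\mu_{n+1})/2$. These functions are $1$-Lipschitz and comparable to the lengths of the intervals of level $n$ near $x$. Since $l_n>2l_{n+2}$, we have $\mu_n\ge(1+\eta)\mu_{n+2}$. Thus, for a smaller $\eta$,
\begin{equation}\label{E4}
m_{n+1}\le(1-\eta)m_n .
\end{equation}

\begin{lemma}\label{L4}
There is an increasing function $d$ on $(0,\eta]$, with $d(t)/d(t')\le(t/t')^\eta$ for $t<t'$, such that
$$|w-c|\asymp\dist(w,\Delta)\asymp d(t)\quad\text{for } w=\pi(x+iy),\ |x|\lesssim t,\ y\asymp t.$$
\end{lemma}
\begin{proof}
Quasidisks are uniform domains. So $c$ is joined to $p$ in $\hat B_0$ by an arc $\beta$ of length $u_0\lesssim\diam\Delta$ which, parametrized by length, satisfies $\dist(\beta(u),\partial\hat B_0)\gtrsim\min(u,u_0-u)$. Since $\dist(p,\Delta)\gtrsim\diam\Delta$, we get $\dist(\beta(u),\Delta)\asymp u$.

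Let $d(t)$ be the first $u$ for which $\beta(u)$ has depth $t$. Bounding the hyperbolic length of $\beta$ gives $\log(t'/t)\lesssim\log(d(t')/d(t))$. By \eqref{E3}, $w$ is at bounded hyperbolic distance from $\beta(d(t))$, and Koebe's theorem gives the rest.
\end{proof}

\begin{lemma}\label{L5}
For $0\le j\le q_{n+1}$, the maps $g^j$ are uniformly quasisymmetric on intervals $I$ with $\|I\|\lesssim l_n$.
\end{lemma}
\begin{proof}
We first treat $g$. By \eqref{E3}, it extends univalently to the disk of radius $\eta\dist(x,\ZZ)$ about $x$, and there it omits $g(\ZZ)$. Koebe's theorem, applied to this extension and to the one in $(*)$, gives
$$g'(x)\asymp\dist(g(x),g(\ZZ))/\dist(x,\ZZ).$$
Together with $g'\le2$, this shows that $g'\asymp1$ away from $\ZZ$, and that $\log|g(x)-g(0)|$ is a bi-Lipschitz function of $\log|x|$ on each side of $0$.

To compare the two sides, let $w_\pm(t)=\pi(\pm t+i\eta t/2)$ for small $t>0$. The distances from $w_\pm(t)$ to $c$ and to $\overline\Delta\cup B_0$ are $\asymp d(t)$. As $f(z)-f(c)=(z-c)^2$, we get $\dist(f(w_\pm(t)),\Delta)\asymp d(t)^2$. Suppose $g(t)-g(0)=g(0)-g(-t')$. Then $f(w_+(t))$ and $f(w_-(t'))$ are at bounded hyperbolic distance in $\Omega$. So $d(t)\asymp d(t')$, and hence $t\asymp t'$. Thus $g$ is uniformly quasisymmetric.

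The rest is the usual argument for critical circle maps. Assume $\|I\|\asymp l_n$, and enlarge $I$ by an interval of level $n$ on each side. Only boundedly many of the first $q_{n+1}$ images of the enlarged interval meet $\ZZ$. Between these times the distortion on the image of $I$ is bounded, by $(*)$ and Koebe's theorem. So $g^j|_I$ is a composition of boundedly many uniformly quasisymmetric maps.
\end{proof}

\subsection{Almost invariant domains}
For $0<t\le1$, set
$$V(t)=\overline\Delta\cup\pi\{x+iy:\ 0<y<t\,m_n(x)\}.$$
In this subsection $t$ is fixed, constants may depend on it, and $\rho$ is the hyperbolic distance of $V(t)$.

Near the curve $\Gamma=\partial V(t/2)$, the distances to $\partial V(t)$ and to $\Delta$ are comparable. So the hyperbolic metrics of $V(t)$ and $\Omega$ are comparable there. In particular, $\Gamma$ has $\rho$-length $\asymp q_{n+1}$, and its points lying above $c_1,\dots,c_{q_{n+1}}$ are at mutual $\rho$-distance $\gtrsim1$. The same holds for $\partial V(t')$ with any fixed $t'<t$.

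For $0\le j\le q_{n+1}$, we extend $f^j|_{\overline\Delta}$ to a uniformly quasiconformal homeomorphism $h_j$ of $V(t)$. The map
$$x+iy\mapsto\int_0^x\frac{du}{m_n(u)}+\frac{iy}{t\,m_n(x)}$$
straightens the lifted collar quasiconformally onto a strip. In this coordinate $g^j$ is quasisymmetric and sends unit intervals to intervals of length $\asymp1$, by Lemma \ref{L5}. Its Beurling--Ahlfors extension sends the top of the strip to a Lipschitz graph of height $\asymp1$, and a vertical rescaling makes it preserve the strip. The pieces fit together because the quasicircle $\partial\Delta$ is removable. The maps $h_j^{\pm1}$ are uniformly continuous quasi-isometries for $\rho$.

\begin{lemma}\label{L6}
There is $\varepsilon=\varepsilon(t)\in(0,t/2)$ such that $f^j(w)\in V(t)$ and $\rho(f^j(w),h_j(w))\lesssim1$ for all $w\in\overline{V(\varepsilon)}$ and $0\le j\le q_{n+1}$. Moreover, $\rho(c,\Gamma)\lesssim1$.
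\end{lemma}
\begin{proof}
\emph{Step 1.} The map $h_{q_n}$ moves the points of $\Gamma$ a bounded distance. A point $z$ inside $\Gamma$ lies on two perpendicular geodesic segments with ends on $\Gamma$. By the stability of quasi-geodesics, $h_{q_n}(z)$ is at bounded distance from both, hence from $z$. Taking $z=c_{-q_n}$ and using Theorem \ref{TB}(2), we get
$$\diam B_{q_n}\lesssim|c_{-q_n}-c|\lesssim\dist(c,\partial V(t)).$$

\emph{Step 2.} Put $m=m_n(0)$. By $(*)$ and Lemma \ref{L5}, $g^{-q_n}$ is univalent on a disk of radius $\asymp m$ about $0$, with derivative $\asymp1$ at $0$. Follow an arc in $B_0$ from $c$ to $p$ until its depth is a small fixed multiple of $m$, and pull it back. We find a point $\pi(x+iy)\in B_{q_n}$ with $|x|\lesssim m$ and $y\asymp m$. By Lemma \ref{L4} and Step 1,
$$d(m)\lesssim\dist(c,\partial V(t)).$$
By Lemma \ref{L4} again, for each fixed $L$ the cone $\pi\{|x|\le Ly,\ y\le\varepsilon m\}$ has $\rho$-diameter tending uniformly to $0$ with $\varepsilon$. Applying the maps $h_k^{\pm1}$, we get the same for the corresponding cones at all $c_k$ with $|k|\le q_{n+1}$.

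In particular, each such $c_k$ is at bounded distance from the point of $\Gamma$ above it. Hence a $\rho$-ball of radius $1$ contains boundedly many of $c_1,\dots,c_{q_{n+1}}$.

\emph{Step 3.} Let $z=c_{-k}$ with $0\le k<j$. Let $O'\subset O$ be the components containing $z$ of the preimages, under $f^j$, of the $\rho$-balls of radii $1/2$ and $1$ about $f^j(z)$. By Step 2, $f^j|_O$ has bounded degree. So $O\setminus\overline{O'}$ has modulus $\gtrsim1$, and $\dist(z,\partial O)\gtrsim\diam O'$. Since $f^j=h_j$ on $\overline\Delta$, the set $O'$ contains a subcontinuum of $\overline\Delta$ through $z$ of $\rho$-diameter $\gtrsim1$. Therefore $O$ contains a $\rho$-ball of radius $\gtrsim1$ about $z$.

\emph{Step 4.} Let $w=\pi(x+iy)$ with $y\le\varepsilon m_n(x)$. Put $J=[x-Ly,x+Ly]$, where $L$ is a large constant and $\varepsilon$ is then chosen small. If $J$ contains a lift of some $c_{-k}$ with $0\le k<j$, the conclusion follows from Steps 2 and 3.

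Otherwise, by Lemma \ref{L5} and $(*)$, $g^{-j}$ is univalent on a disk of radius $r\asymp|g^j(J)|$ about $g^j(x)$, with derivative $\asymp Ly/r$ at the center. These constants do not depend on $L$. So for a large fixed $L$, the point $x+iy$ has a preimage in the concentric disk of radius $r/2$, with imaginary part $\asymp r$. Both $f^j(w)$ and $h_j(w)$ thus have lifts of depth $\asymp r$ within $O(r)$ of $g^j(x)$. Finally, $r/m_n(g^j(x))$ is small with $\varepsilon$, by Lemma \ref{L5}. The conclusion follows.
\end{proof}

\begin{lemma}\label{L7}
For fixed $t'<t$, the Green function $\mathcal G$ of $V(t)$ with pole $0$ satisfies $\mathcal G\asymp l_n$ on $\partial V(t')$.
\end{lemma}
\begin{proof}
The function $\min(\mathcal G,1)$ changes by a bounded factor over bounded $\rho$-distances, so we may take $t'=\varepsilon$. Let $M=\mathcal G(w)$ be the maximum of $\mathcal G$ on $\partial V(\varepsilon)$. Choose $z$ with $\mathcal G(z)=2M$ and $\rho(z,w)\lesssim1$. By the maximum principle, $z\in V(\varepsilon)$ and the Green function of $V(\varepsilon)$ is at least $M$ at $z$. The Schwarz lemma gives $\mathcal G(f^j(z))\ge M$ for $0\le j\le q_{n+1}$.

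The points $h_j(w)$, and hence the points $f^j(z)$, come within bounded distance of every point of $\partial V(\varepsilon)$. Thus $\min(\mathcal G,1)\asymp\min(M,1)$ on this curve. The curve surrounds $0$, has length $\asymp q_{n+1}$, and contains $q_{n+1}$ points at mutual distance $\gtrsim1$. For large $n_0$, this forces $M\asymp1/q_{n+1}$.
\end{proof}

From now on $V=V(1)$ and $\varepsilon=\varepsilon(1)$, and we define $U_n=V(\varepsilon)$. Lemma \ref{L7} with $t=\varepsilon$, together with \eqref{E4}, gives $y_n\ge\delta$ on $U_{n+1}$. The rest of (a) follows from Lemmas \ref{L6} and \ref{L7} with $t=1$, since $V$ is uniformly bounded.

A point $z$ with $y_n(z)\le Y$ is within $\rho$-distance $C(Y)$ of some $w\in\partial U_n$. Choose $j\le q_{n+1}$ with $\rho(h_j(w),c)\lesssim1$. Then $\rho(f^j(z),c)$ is bounded in terms of $Y$. By (a) and Koebe's theorem,
$$r_n(c)\asymp\dist(c,\partial U_n)\asymp\dist(c,\partial V),$$
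where the last two distances are both $\asymp d(m)$ by Step 2. This gives (b).

\subsection{The commuting pair $(F,G)$ and its renormalization}
Define $\tilde R:\HH\to V\setminus\{0\}$ in the same way as $R_n$, with the same period $1/l_n$. Let $0\le j\le q_{n+1}$. On $\partial U_n$, the maps $f^j$ and $h_j$ are homotopic in $V\setminus\{0\}$, so $0$ is the only zero of $f^j$ in $U_n$. Hence $f^j\circ R_n=\tilde R\circ\tilde F_j$, where $\tilde F_j-\mathrm{id}$ is periodic and has a limit at $+i\infty$. By Lemmas \ref{L6} and \ref{L7} and the maximum principle, $\im(\tilde F_j-\mathrm{id})$ is bounded.

The map $\iota=\tilde F_0$ is univalent, its image contains $\{\im W>O(1)\}$, and $|\iota'|\asymp1$ on $\{\im W\ge\delta/2\}$. Call $W$ \emph{high} if $\im W$ exceeds a suitable universal constant. For high $W$, the maps $F_j=\iota^{-1}\circ\tilde F_j$ are defined, commute, and satisfy
\begin{equation}\label{E5}
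\im F_j(W)=\im W+O(1),\qquad F_j'(W)=1+O(1/\im W).
\end{equation}

For $j=q_n$ and $j=q_{n+1}$, the map $h_j$ moves the points of $\partial U_n$ a bounded distance. So we can choose these two lifts with $\tilde F_j-\iota$ bounded on $\HH$. Put
$$F=F_{q_n},\qquad G=F_{q_{n+1}},\qquad\tau=\tilde F_{q_{n+1}}-\iota.$$
The multiplier at $0$ shows that $F(W)-W\to\pm1$ and $G(W)-W\to\mp1/A_n$ as $\im W\to\infty$.

Order the indices $0\le j<q_{n+1}$ cyclically by $j\mapsto j+q_n\bmod q_{n+1}$. Successive points $F_j(W)$ then differ by $F$ or by $G^{-1}\circ F$, modulo the period. Letting $\im W\to\infty$ to compute the winding number, we obtain:
\begin{itemize}
\item[$(**)$] For high $W$, the points $F_j(W)$ form a closed chain with bounded steps which winds once around the cylinder $\HH/l_n^{-1}\ZZ$.
\end{itemize}
By commutation and \eqref{E5}, each of the functions $u=F-\mathrm{id}$ and $u=G-\mathrm{id}$ satisfies
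\begin{equation}\label{E6}
u(F_j(W))=u(W)\big(1+O(1/\im W)\big).
\end{equation}
With $(**)$, this shows that $F-\mathrm{id}$ oscillates by $O(1/y)$ on the line $\im W=y$. Its mean there is $\pm1$. Hence
\begin{equation}\label{E7}
F(W)=W\pm1+O(1/\im W).
\end{equation}

\begin{lemma}\label{L8}
There are $\kappa_n$ and $\Lambda_n$ as described in {\rm(c)} such that, for $\im W\ge\delta$ and each fixed $0<r\le\delta/2$,
$$\max_{|W'-W|\le r}|\tau(W')|\asymp1/\Lambda_n(\im W).$$
\end{lemma}
\begin{proof}
Normalize $R_n$ so that $c=R_n(W_c)$ with $W_c\in i\RR$. By \eqref{E5}, \eqref{E7} and the standard construction of Fatou coordinates (\cite{Yo}, \cite[Appendix A.2]{Sh}), gluing the sides of the half-strip between a high vertical half-line and its $F$-image gives a punctured disk. We obtain a univalent map $\Phi$ on a cone $\{\im W>|\mathrm{Re}\,W|+O(1)\}$ with $\Phi\circ F=\Phi\pm1$. Koebe's theorem gives $\Phi'=1+O(1/\im W)$ on a narrower cone.

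Since $G$ commutes with $F$, after adding a constant to $\Phi$ the formula
$$\xi\big(e^{2\pi i\Phi(W)}\big)=\Phi(G(W))-\Phi(W)$$
defines a uniformly bounded holomorphic function $\xi$ on $\mathbb D$. Here $|\xi(0)|=1/A_n$, the circle $|w|=1/2$ corresponds to points of bounded height, and $|\xi|\asymp|\tau|$ at corresponding points.

As $c$ is critical, $|\tau'(W_c)|=|\iota'(W_c)|\asymp1$. Since $\tau$ is bounded on $\HH$ and $\im W_c\asymp1$, the two-constants theorem gives $\max_{|w|\le1/2}|\xi|\gtrsim1$. By Jensen's formula, $\xi$ has boundedly many zeros $w_1,\dots,w_k$ in $|w|<3/4$. Dividing them out and using Harnack's inequality, we get
\begin{equation}\label{E8}
|\xi(w)|\asymp\prod_i|w-w_i|,\qquad|w|\le1/2.
\end{equation}
So the renormalized map $w\mapsto we^{2\pi i\xi(w)}$ moves points at the speed of the vector field $w\prod_i(w-w_i)\,\partial_w$. This field takes the place of $z(\epsilon-z^q)\,\partial_z$ in \cite{BC,QQ}.

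Let $b(y)=|e^{2\pi i\Phi(iy)}|$ for $y\ge y_*$, where $b(y_*)=1/2$, and let $b(y)=e^{y_*-y}/2$ for $0\le y\le y_*$. Then $1\le-(\log b)'\le10$. Define
$$\Lambda_n(y)=\prod_i\max(b(y),|w_i|)^{-1},$$
and let $\kappa_n$ be the least $y\ge0$ with $b(y)\le|w_i|$ for all $i$. Since $\prod_i|w_i|\asymp1/A_n$, these have the properties listed in (c).

For high $W\in i\RR$, the required estimate follows from \eqref{E8}, also on disks at bounded distance from $W$. It extends to all high $W$ by $(**)$ and \eqref{E6}, and to bounded heights by the two-constants theorem.
\end{proof}

\subsection{Perturbed Fatou coordinate}
Write $\chi=\chi_n$, $A=A_n$ and $\kappa=\kappa_n$. Let $F^+$ be the map $F$ of level $n+1$. It lifts $f^{q_{n+1}}$, so for high $Z$,
$$\tilde F_{q_{n+1}}(\chi(Z))=\iota(\chi(F^+(Z))).$$
By \eqref{E7}, $\chi^{-1}$ therefore conjugates $G$ to a map close to a unit translation on a whole half-plane, however large $A$ is. It serves as our perturbed Fatou coordinate. Koebe's theorem for $\iota\circ\chi$ gives, for high $Z$,
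\begin{equation}\label{E9}
|\chi'(Z)|\asymp|\tau(\chi(Z))|.
\end{equation}

\emph{Proof of (c).} Let $Z$ be high, $W=\chi(Z)$ and $\Lambda=\Lambda_n(\im W)$. Lemma \ref{L8} and \eqref{E9} give $|\chi'(Z)|\lesssim1/\Lambda$.

For the lower bound, move vertically upward from $Z$ until the image under $\chi$ first reaches distance $\delta/4$ from $W$. The image arc has diameter at least $\delta/4$. By Lemma \ref{L8} and the two-constants theorem, it contains a point $\chi(Z_1)$ at which $|\tau|\gtrsim1/\Lambda$. By Koebe's theorem, the image of the upper half of $[Z,Z_1]$ has diameter $\gtrsim|Z_1-Z|/\Lambda$. So $|Z_1-Z|\lesssim\Lambda$. On $[Z,Z_1]$, Cauchy's estimate and \eqref{E9} give
$$|(\tau\circ\chi)'|\lesssim|\tau\circ\chi|/\Lambda .$$
Integrating, we get $|\chi'(Z)|\asymp1/\Lambda$. Koebe's theorem extends this to $\im Z\ge\delta/2$.

It remains to prove the last inequality in (c). It is clear if $\im Z$ is bounded or if $\im\chi(Z)\ge\kappa$. Otherwise, consider the disk of radius $\im Z/2$ about $Z$. Its image contains a disk of radius $\gtrsim|\chi'(Z)|\im Z$ about $\chi(Z)$, and on that image $\Lambda_n\circ\im$ varies by a bounded factor. Since $(\log\Lambda_n)'\ge1$ below $\kappa$, the radius is bounded.

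\emph{Proof of (d).} If $\im Z\ge A$, then (c) forces $\Lambda_n(\im\chi(Z))\asymp A$. So $|\chi'(Z)|\asymp1/A$ and $\im\chi(Z)\ge\kappa-O(1)$. Also by (c),
\begin{equation}\label{E10}
|\chi'|\lesssim1/A\quad\text{wherever }\im\chi\ge\kappa.
\end{equation}
Let $L$ be a large constant. Both heights of $c$ are bounded. Moving vertically from $c$ in the coordinate of level $n+1$ and using \eqref{E10}, we reach a point $z$ with
$$y_{n+1}(z)=LA,\qquad y_n(z)=\kappa+O(L).$$
Comparing Green functions gives $y_n\ge y_{n+1}/A$, so $z$ is high at both levels.

By \eqref{E5}, both heights of $f^j(z)$, $0\le j<q_{n+1}$, are within $O(1)$ of those of $z$. Join these points by segments in the coordinate of level $n$, as in $(**)$. By Koebe's theorem, the $\chi$-image of the disk of radius $LA/2$ about each of them contains a disk of radius $\gtrsim L$. For a large fixed $L$, the resulting closed curve therefore lies in $U_{n+1}\cap\{y_{n+1}\le2LA\}$.

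This curve surrounds $0$, and $y_n-y_{n+1}/A=\kappa+O(1)$ on it. The left side is harmonic on all of $U_{n+1}$, so the same estimate holds on $\{y_{n+1}>2LA\}$. The bound $|\chi'|\lesssim1/A$ extends it to $\{y_{n+1}\ge A\}$. Finally, \eqref{E10} gives $y_n\le\kappa+O(1)$ on $\{\delta/2\le y_{n+1}\le A\}$.

\emph{General Brjuno numbers.} Let $\alpha^{(k)}=[0;a_1,\dots,a_k,1,1,\dots]$. For fixed $n$, property (a) shows that the Riemann maps $\varphi_n$ for $\alpha^{(k)}$ are uniformly bounded and have no constant limit. Along a diagonal subsequence, all the $\varphi_n$, $\chi_n$, $\Lambda_n$ and $\kappa_n$ converge, and (a)--(d) pass to the limit.

By the theorem on perturbed Siegel disks \cite{BC,QQ}, the disks $\Delta_{\alpha^{(k)}}$ have lower asymptotic density at least $1/2$ in every nonempty open subset of $\Delta_\alpha$. So every point of $\overline{\Delta_\alpha}$ is a limit of points of these disks. Such points have $y_n\ge\delta$, and hence $\overline{\Delta_\alpha}\subset U_n$. This proves Proposition \ref{P}. \qed

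\section{The proof of Theorem \ref{T3}}
We use the following form of parabolic explosion \cite[\S\S1.3--1.4]{BC}. Let $\beta=[0;b_1,b_2,\dots]$ be a Brjuno number with approximants $p_n/q_n$, and let $0<r<r'<1$. Put
$$\beta_n=[0;b_1,\dots,b_n,\lceil r^{-q_n}\rceil,1,1,\dots],\qquad\epsilon_n=\beta_n-p_n/q_n,$$
so that $|\epsilon_n|^{1/q_n}\to r$. Along a subsequence, there are holomorphic maps $\psi_n$ fixing $0$ and converging locally uniformly to a conformal isomorphism $\psi:\mathbb D\to\Delta_\beta$, with the following two properties. The map $\psi_n$ sends the $q_n$-th roots of $\epsilon_n$ to a cycle of $P_{\beta_n}$, and
$$\Delta_{\beta_n}\supset\psi_n\left\{z:\ \left|\frac{z^{q_n}}{z^{q_n}-\epsilon_n}\right|<\frac{r'^{q_n}}{r'^{q_n}+|\epsilon_n|}\right\}.$$
For large $n$, the set in braces contains any given disk about $0$ of radius less than $r$. It also contains the $q_n$ radii $\{z^{q_n}/\epsilon_n\le0,\ |z|<r'\}$.

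Given a domain $O$ with $0\in O\Subset\Delta_\beta$, choose $r<r_1<r_2<r'$ with $O\Subset\psi(\{|z|<r\})$. For large $n$, there is a domain $O'\Subset\Delta_{\beta_n}$ containing $O$ and the images of these radii up to $|z|=r_2$.

Suppose that $\alpha$ is very close to $\beta_n$ and $O'\subset\Delta_\alpha$. Between any two consecutive radii there is a point of modulus less than $r_1$ whose image is a nonzero periodic point of $P_\alpha$. This image lies in the unbounded connected set $\mathbb C\setminus\Delta_\alpha$. So for every $t\in(r_1,r_2)$, the image of the arc of $|z|=t$ between the two radii meets $\partial\Delta_\alpha$. Thus $\partial\Delta_\alpha$ contains $\gamma q_n^2$ points at mutual distance at least $\gamma/q_n$, where $\gamma>0$ does not depend on $n$.

Start from any $\beta$ and repeat this step, replacing $(\beta,O)$ by $(\beta_n,O')$. At the $k$-th step, take $n$ so large that $\gamma/q_n<1/k$ and $\gamma q_n^2\ge(q_n/\gamma)^{2-1/k}$. Confine all later choices to a closed interval about $\beta_n$ which is small enough for the argument above and omits the $k$-th rational number.

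The limit $\alpha$ is irrational and can be taken arbitrarily close to the initial number. Each of the domains $O$ consists of points with bounded orbits under all later polynomials, hence under $P_\alpha$. So $P_\alpha$ is linearizable, $\alpha$ is a Brjuno number, and all these domains lie in $\Delta_\alpha$. The counts above show that $\partial\Delta_\alpha$ has upper box dimension $2$. \qed

\begin{thebibliography}{CDY}
\bibitem[ABC]{ABC} A. Avila, X. Buff and A. Ch\'eritat, \emph{Siegel disks with smooth boundaries}, Acta Math. 193 (2004).
\bibitem[Br]{Br} A. D. Brjuno, \emph{Analytic form of differential equations}, Trudy Moskov. Mat. Ob\v s\v c. 25 (1971).
\bibitem[BC]{BC} X. Buff and A. Ch\'eritat, \emph{Quadratic Julia sets with positive area}, Ann. of Math. 176 (2012).
\bibitem[Ch]{Ch} D. Cheraghi, \emph{Typical orbits of quadratic polynomials with a neutral fixed point: Brjuno type}, Comm. Math. Phys. 322 (2013).
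\bibitem[CDY]{CDY} D. Cheraghi, A. DeZotti and F. Yang, \emph{Dimension paradox of irrationally indifferent attractors}, arXiv preprint (2020).
\bibitem[Do]{Do} A. Douady, \emph{Disques de Siegel et anneaux de Herman}, Ast\'erisque 152--153 (1987).
\bibitem[DLi]{DLi} D. Dudko and W. R. Lim, \emph{Uniform bounds for bubbles of neutral quadratic polynomials}, arXiv:2609.15500.
\bibitem[DL]{DL} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.
\bibitem[GJ]{GJ} J. Graczyk and P. Jones, \emph{Dimension of the boundary of quasiconformal Siegel disks}, Invent. Math. 148 (2002).
\bibitem[Lim]{Lim} W. R. Lim, \emph{Lebesgue measure of the postcritical set of neutral quadratic polynomials}, arXiv:2609.35563.
\bibitem[Mc]{Mc} C. McMullen, \emph{Self-similarity of Siegel disks and Hausdorff dimension of Julia sets}, Acta Math. 180 (1998).
\bibitem[PM]{PM} R. P\'erez-Marco, \emph{Fixed points and circle maps}, Acta Math. 179 (1997).
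\bibitem[PZ]{PZ} C. L. Petersen and S. Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004).
\bibitem[QQ]{QQ} J. Qiao and H. Qu, \emph{On the area rate of perturbed Siegel disks}, arXiv preprint (2021).
\bibitem[Sh]{Sh} M. Shishikura, \emph{The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets}, Ann. of Math. 147 (1998).
\bibitem[SY]{SY} M. Shishikura and F. Yang, \emph{The high type quadratic Siegel disks are Jordan domains}, J. Eur. Math. Soc. 27 (2025).
\bibitem[Yo]{Yo} J.-C. Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque 231 (1995).
\end{thebibliography}
\end{document}
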